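\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Thermodynamic limit for critical long-range interactions]{The thermodynamic limit for elastic\\ and other critical long-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the thermodynamic limit exists for classical and quantum lattice systems with an even, conditionally convergent pair interaction of order $|x|^{-d}$, such as the elastic interaction in a coherent alloy. The anisotropy, the temperature, the external field and the shape of the sample are arbitrary. The limit is the minimum of a nonlocal functional built from a single shape-independent free energy density. This density is quasiconvex rather than convex, and we show that quasiconvexity is exactly the stability condition for these systems. For ellipsoids the uniform state is always optimal, which gives an explicit formula for the dependence on the shape.
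\end{abstract}

\maketitle

\section{Introduction and statement of the main results}
A lattice system with a summable interaction has a free energy per site that is convex in the composition and independent of the shape of the sample \cite{Ru}. Misfitting atoms in a crystal fall just outside this theory. They interact through the strain they produce, and this interaction decays like $|x|^{-d}$ in dimension $d$. Here we construct the thermodynamic limit at this critical rate of decay.

Let $d\ge2$. Each site $x\in\Z^d$ carries a copy of $\mathbb C^q$ and a copy $S_x$ of a vector $S=(S^1,\dots,S^n)$ of Hermitian matrices. The Hamiltonian of a finite set $\Lambda\subset\Z^d$ is
\begin{equation}\label{H}
H_\Lambda=\sum_{X\subset\Lambda}\Phi(X)+\frac12\sum_{x,y\in\Lambda}S_x\cdot J(x-y)S_y .
\end{equation}
The short-range part $\Phi$ is translation invariant, each $\Phi(X)$ is Hermitian and acts on the sites of $X$, and $\sum_{X\ni0}\|\Phi(X)\|/|X|<\infty$. The system is \emph{classical} if all these matrices are diagonal.

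The long-range part $J$ consists of the Fourier coefficients of a function $\widehat J$ on the torus $\R^d/2\pi\Z^d$, with values in the real symmetric $n\times n$ matrices. We assume that $\widehat J$ is even and continuous away from $0$, and that
\begin{equation}\label{hyp}
\widehat J(k)-M(k)\to0\quad\text{as }k\to0,
\end{equation}
where $M$ is even, homogeneous of degree $0$ and continuous on $\R^d\setminus\{0\}$. No sign condition is imposed. We write $T$ for the Fourier multiplier with symbol $M$ on $L^2(\R^d;\R^n)$.

These assumptions hold if $J(x)=K(x)$ for $x\ne0$, where $K$ is a smooth even kernel with symmetric values, homogeneous of degree $-d$ and with mean zero on the sphere (see Section~\ref{sec:mult}).

\subsection{Motivation}
Models of the form \eqref{H} are standard in the theory of coherent alloys; see Khachaturyan \cite{Kh} and the review of Fratzl, Penrose and Lebowitz \cite{FPL}. Their expected thermodynamics is unusual. Cahn \cite{Ca} and Cahn and Larch\'e \cite{CL} argued that the common tangent construction fails for coherent phases. Wagner and Horner \cite{WH} predicted that the phase transition of hydrogen in a metal depends on the shape of the sample and on its boundary conditions. The macroscopic description adds a local free energy to the energy of continuum elasticity. The problem is to derive this description from the partition function. In an anisotropic crystal, fluctuations on every scale between the lattice and the sample contribute to the elastic energy, so even the existence of a local free energy requires a proof.

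The closest rigorous results known to us are the following. For magnetic dipoles on a lattice, Griffiths \cite{Gr} proved that the free energy exists in zero field, and Banerjee, Griffiths and Widom \cite{BGW} extended this to fluids. Their arguments use the symmetry $S\mapsto-S$ and the particular form of the magnetostatic energy, and they leave open the case of a nonzero field. An alloy has in general neither feature. At zero temperature, Kohn \cite{Ko} computed the relaxed energy of two elastic phases, and James and M\"uller \cite{JM} studied continuum limits of dipole energies. Koteck\'y and Luckhaus \cite{KL} obtained a large deviation principle and a quasiconvex free energy for classical gradient models, whose interaction has finite range.

\subsection{Main results}
Let $Q=(0,1)^d$, and let $\Omega\subset\R^d$ be bounded and open with $|\partial\Omega|=0$. For $L>0$ set
\[
\Lambda_L=\Lambda_L(\Omega)=\{x\in\Z^d: x+Q\subset L\Omega\}.
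\]
A function $v$ on $\Lambda_L$ is extended by zero and rescaled to the step function $v^L(y)=v(\lfloor Ly\rfloor)$. In particular this defines the matrix-valued field $S^L$, and we write $S^L(\phi)=\int S^L\cdot\phi$.

The expectations of $S$ in all one-site states form a compact convex set $\cR\subset\R^n$. We denote by $\cU(\Omega)$ the set of measurable \emph{profiles} $u:\Omega\to\cR$, extended by zero. For a state $\rho$ on $\Lambda$ and $\beta\in(0,\infty]$, the free energy is
\[
F(\rho)=\rho(H_\Lambda)-\beta^{-1}s(\rho),\qquad s(\rho)=-\tr\rho\log\rho .
\]
States $\rho_L$ on $\Lambda_L$ \emph{concentrate at} $u$ if
\[
\rho_L\big((S^L(\phi)-\la u,\phi\ra)^2\big)\to0\quad\text{as }L\to\infty,\quad\text{for all }\phi\in L^1(\Omega;\R^n).
\]

External fields and boundary conditions enter through a functional $G$. We call $G$ \emph{admissible} if
\begin{equation}\label{G}
G(u)=-\la h,u\ra+\tfrac12\la u,Bu\ra,
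\end{equation}
where $h\in L^2(\Omega;\R^n)$ and $B$ is a bounded symmetric operator on this space such that $\chi_AB\chi_A$ is compact for every compact $A\subset\Omega$. For classical systems we also admit every $G$ that is weakly$^*$ continuous on bounded subsets of $L^\infty(\Omega;\R^n)$.

\begin{theorem}\label{main}
There is a bounded lower semicontinuous function $f:\cR\to\R$, independent of $\Omega$, such that the functional
\[
I_\Omega(u)=\int_\Omega f(u)\,dy+\frac12\la u,Tu\ra,\qquad u\in\cU(\Omega),
\]
has the following properties.
\begin{itemize}
\item[(a)] If $\rho_L$ concentrate at $u$ along a sequence $L\to\infty$, then $\liminf L^{-d}F(\rho_L)\ge I_\Omega(u)$.
\item[(b)] For every $u\in\cU(\Omega)$ there are states $\rho_L$ concentrating at $u$ with $L^{-d}F(\rho_L)\to I_\Omega(u)$.
\item[(c)] For every admissible $G$,
\begin{equation}\label{limit}
\lim_{L\to\infty}-\frac1{\beta L^d}\log\tr e^{-\beta(H_{\Lambda_L}+L^dG(S^L))}=\min_{\cU(\Omega)}\,(I_\Omega+G).
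\end{equation}
For $\beta=\infty$ the left-hand side is the limit of $L^{-d}$ times the ground state energy.
\end{itemize}
\end{theorem}

For classical systems with $\beta<\infty$, part (c) and Bryc's theorem \cite[Theorem~4.4.2]{DZ} give a large deviation principle for $S^L$ under the Gibbs measure. It holds in the weak$^*$ topology, with speed $L^d$ and rate function $\beta(I_\Omega+G-\min(I_\Omega+G))$ on $\cU(\Omega)$.

We say that a bounded Borel function $g:\cR\to\R$ is \emph{$M$-quasiconvex} if
\begin{equation}\label{qc}
g(\widehat u_0)\le\int_Qg(u)\,dy+\frac12\sum_{k\in\Z^d\setminus\{0\}}\widehat u_k^{\,*}M(k)\widehat u_k\qquad\text{for all }u\in\cU(Q),
\end{equation}
where $\widehat u_k$ are the Fourier coefficients of $u$. This is a version of the quasiconvexity of Morrey and of Fonseca and M\"uller \cite{FM} in which the differential constraint is replaced by an energy.

\begin{theorem}\label{ell}
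The function $f$ of Theorem~\ref{main} has the following properties.
\begin{itemize}
\item[(a)] It is $M$-quasiconvex. In particular $f(m)+\frac12m\cdot M(\xi)m$ is convex for every $\xi\ne0$.
\item[(b)] Let $E$ be the image of the unit ball under an invertible matrix $A$, and let $D_E$ be the mean of $M(A^{-T}\omega)$ over $\omega\in\mathbb S^{d-1}$. Among profiles on $E$ with a given mean, the constant one minimises $I_E$. Hence, for $h\in\R^n$,
\begin{equation}\label{shape}
\lim_{L\to\infty}\frac1{\beta|\Lambda_L(E)|}\log\tr e^{-\beta(H_{\Lambda_L(E)}-\sum_xh\cdot S_x)}
=\max_{m\in\cR}\Big\{h\cdot m-f(m)-\frac12m\cdot D_Em\Big\}.
\end{equation}
\item[(c)] Conversely, given $M$, every continuous $M$-quasiconvex function on a convex polytope is a uniform limit of functions $f$ arising from classical systems that satisfy \eqref{hyp}.
\end{itemize}
\end{theorem}

By (a) the function $f(m)+\frac12m\cdot D_Em$ is convex, so it is recovered from \eqref{shape} by a Legendre transform. The equation of state of a ball therefore determines the free energy for every shape and every admissible $G$. For dipoles, \eqref{shape} is the demagnetisation correction discussed in \cite{Gr,BGW}.

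The proof of Theorem~\ref{main} rests on one estimate, Lemma~\ref{local}. Up to a small error, $J$ differs from an interaction of range $Np$ by a term controlled by local averages on the scale $p$, and $N$ \emph{does not depend on} $p$. This lets us compare samples of unrelated sizes without analysing the intermediate scales. We combine it with two familiar ideas: subadditivity under constraints, as in Lanford \cite{La} and Lebowitz and Penrose \cite{LP}, and blow-up at Lebesgue points, as in \cite{FM,KL}.

The functional $I_\Omega$ need not be convex (Remark~\ref{nonconvex}), so Theorem~\ref{ell}(b) cannot be read off from an Euler--Lagrange equation. We deduce it from quasiconvexity and from the constancy of $T\chi_E$ on $E$.

\subsection{Structure of the paper}
Section~2 contains the estimates on the interaction. Theorem~\ref{main} is proved in Section~3 and Theorem~\ref{ell} in Section~4. Section~5 treats periodic boundary conditions and elastic bodies with clamped or free surfaces.

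\section{Notation and preliminary estimates}
We write $C$ for constants that may depend on the model, but not on $L$ or on the auxiliary parameters $\ep,\delta,N,p$. From Section~3 on they may also depend on $\Omega$ and $G$.

For finite families of Hermitian matrices $V=(V_\alpha)$, $V'=(V'_\alpha)$ and a real symmetric matrix $A$, set $\la V,AV'\ra=\sum A_{\alpha\alpha'}V_\alpha V'_{\alpha'}$. Diagonalising $A$ shows that $\la V,AV\ra\ge0$ if $A\ge0$. Thus inequalities between real quadratic forms remain valid for noncommuting variables. Moreover,
\begin{equation}\label{CS}
\|\la V,AV'\ra\|\le\|A\|\,\|\la V,V\ra\|^{1/2}\|\la V',V'\ra\|^{1/2}.
\end{equation}
We identify $J$ with a convolution operator on $\ell^2(\Z^d;\R^n)$, of norm $\sup\|\widehat J(k)\|$. In particular $\|H_\Lambda\|\le C|\Lambda|$.

\subsection{Homogeneous multipliers}\label{sec:mult}
Every $M$ occurs in \eqref{hyp}. Indeed, define $J_M$ by $\la v,J_Mv\ra=\la v^1,Tv^1\ra$. Then
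\[
\widehat J_M(k)=\sum_{j\in\Z^d}M(k+2\pi j)\,|\widehat\chi_Q(k+2\pi j)|^2 .
\]
The weights are continuous, they sum uniformly to $1$, and only the one with $j=0$ is nonzero at $k=0$. So \eqref{hyp} holds.

If $T$ is the principal value convolution with a smooth kernel $K$ as in the introduction, then $J_M(x)-K(x)=O(|x|^{-d-1})$. The difference has a continuous symbol. Hence $J=K$ satisfies \eqref{hyp} after a constant matrix is added to $M$.

The next fact goes back to Eshelby \cite{Es} in the elastic case. We use the general form proved by Mateu, Mora, Rondi, Scardia and Verdera.

\begin{lemma}\label{const}
For an ellipsoid $E$ and $m\in\R^n$ we have $T(m\chi_E)=D_Em$ a.e.\ in $E$.
\end{lemma}

\begin{proof}
By \cite[Lemma~2.3]{MMRSV}, the function $\mathrm{p.v.}\,K*\chi_E$ is constant in $E$ whenever $K$ is even, homogeneous of degree $-d$ and integrable with mean zero on the sphere. If $M$ is smooth, each entry of $T$ is such an operator plus a multiple of the identity \cite[Chapter~III]{St}. Uniform approximation extends the constancy to continuous $M$.

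The constant equals the mean of $T(m\chi_E)$ over $E$. This mean is $D_Em$ by Plancherel's theorem, because $|\widehat\chi_E(\xi)|$ depends only on $|A^T\xi|$.
\end{proof}

\subsection{Locality of the interaction}
For an integer $p\ge1$ let $Q_p=\{0,\dots,p-1\}^d$, and let
\[
A_pv(x)=p^{-d}\sum_{y\in x+Q_p}v(y)
\]
be the moving average on the scale $p$.

\begin{lemma}\label{local}
For every $\ep>0$ the following holds for all sufficiently large integers $N$. For every $p\ge1$ there is a symmetric convolution operator $J_p$, with $J_p(x)=0$ for $|x|_\infty\ge Np$ and $\|J_p\|\le\|J\|$, such that
\begin{equation}\label{loc}
\pm(J-J_p)\le\ep+CA_p^*A_p .
\end{equation}
\end{lemma}

\begin{proof}
Write $|k|$ for the distance from $k$ to $2\pi\Z^d$ in the maximum norm. By \eqref{hyp} near the origin, and by uniform continuity elsewhere,
\[
\eta(t):=\sup\{\|\widehat J(k+k')-\widehat J(k)\|: k\ne0,\ |k'|\le t|k|\}\to0\quad\text{as }t\to0.
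\]
Set $J_p(x)=J(x)\prod_i(1-|x_i|/(Np))_+$. Then $\widehat J_p$ is the convolution of $\widehat J$ with a Fej\'er kernel. This kernel is a probability density, and it gives mass at most $CN^{-1/2}$ to the set $\{|k'|>N^{-1/2}/p\}$. Thus $\|J_p\|\le\|J\|$, and for $|k|\ge1/p$,
\[
\|\widehat J(k)-\widehat J_p(k)\|\le\eta(N^{-1/2})+CN^{-1/2}\le\ep
\]
if $N$ is large. For $|k|\le1/p$ the left-hand side is at most $2\|J\|$, while
\[
|\widehat A_p(k)|=\prod_i\Big|\frac{\sin(pk_i/2)}{p\sin(k_i/2)}\Big|\ge(2/\pi)^d .
\]
So \eqref{loc} holds for the symbols at every $k\ne0$.
\end{proof}

We apply this to fluctuations around a reference function $v:\Lambda\to\cR$. Set $V_x=S_x-v(x)$ and, for $Y\subset\Lambda$,
\[
E_Y=\sum_{X\subset Y}\Phi(X)+\frac12\la V\chi_Y,J(V\chi_Y)\ra,\qquad
W_Y=\sum_{x\in\Z^d}|A_p(V\chi_Y)(x)|^2 .
\]
Note that $0\le W_Y\le C|Y|$.

\begin{lemma}\label{dec}
For every $\ep>0$ there is $N$ with the following property. Let $p\ge1$, let $Y_i$ be disjoint subsets of $\Lambda$, and let $R$ be the set of $x\in\Lambda$ such that no $Y_i$ contains all sites within distance $Np$ of $x$ in the maximum norm. Then
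\[
\pm\Big(E_\Lambda-\sum_iE_{Y_i}\Big)\le C\Big(\ep|\Lambda|+|R|+\sum_iW_{Y_i}\Big).
\]
\end{lemma}

\begin{proof}
Take $N$ as in Lemma~\ref{local}, and so large that the sets of diameter greater than $N$ contribute at most $\ep$ to $\sum_{X\ni0}\|\Phi(X)\|/|X|$. A set $X\subset\Lambda$ of diameter at most $N$ that lies in no $Y_i$ is contained in $R$. The terms with $\Phi$ therefore contribute at most $\ep|\Lambda|+C|R|$.

Replacing $J$ by $J_p$ in all the quadratic terms produces an error of at most $C(\ep|\Lambda|+W_\Lambda+\sum_iW_{Y_i})$. After this replacement, the only pairs $x,y$ that survive in the difference have both sites in $R$. We may thus replace $V$ by $V\chi_R$, and \eqref{CS} bounds the result by $C|R|$.

Finally, a cube $x+Q_p$ either lies in some $Y_i$ or meets $\Lambda$ only in $R$. Hence $W_\Lambda\le\sum_iW_{Y_i}+W_R\le\sum_iW_{Y_i}+C|R|$.
\end{proof}

\section{Existence of the thermodynamic limit}
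Fix bounded functions $\phi_1,\phi_2,\dots$ that are dense in the unit ball of $L^1(\Omega;\R^n)$. Since $\|S^L(\phi)\|\le C\|\phi\|_1$, concentration at $u$ means that
\begin{equation}\label{metric}
\sum_j2^{-j}\rho_L\big((S^L(\phi_j)-\la u,\phi_j\ra)^2\big)^{1/2}\to0 .
\end{equation}
Replacing $u$ by $u'$ changes this sum by at most $\sum_j2^{-j}|\la u-u',\phi_j\ra|$. All diagonal arguments below refer to \eqref{metric}.

\subsection{The free energy density}
We first separate the energy of a profile from the energy of the fluctuations around it.

\begin{lemma}\label{split}
Let $\rho_L$ concentrate at $u$. Form $V$, $E_Y$ and $W_Y$ with reference functions $v_L:\Lambda_L\to\cR$ such that $v_L^L\to u$ in $L^2$. Then:
\begin{itemize}
\item[(i)] $L^{-d}\rho_L(H_{\Lambda_L}-E_{\Lambda_L})\to\frac12\la u,Tu\ra$;
\item[(ii)] $L^{-d}\rho_L(W_{Y_L})\to0$ if $Y_L\subset\Lambda_L$ are lattice cubes and $p=\lfloor\delta L\rfloor$ with $\delta>0$ fixed;
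\item[(iii)] $\rho_L(G(S^L))\to G(u)$ for every admissible $G$.
\end{itemize}
\end{lemma}

\begin{proof}
Define a nonnegative finite rank operator $\Gamma_L$ on $L^2(\Omega;\R^n)$ by $\la\phi,\Gamma_L\phi\ra=\rho_L(V^L(\phi)^2)$. This quadratic form is at most $C\|\phi\|_1^2$ and tends to zero pointwise. It therefore tends to zero uniformly on compact subsets of $L^1$.

(i) On step functions $J$ acts as the multiplier $T_L$ with symbol $\widehat J(\xi/L)$. By \eqref{hyp} and dominated convergence, $T_L\to T$ strongly, so $T_Lv_L^L\to Tu$ in $L^2$. The claim follows from
\[
L^{-d}(H_{\Lambda_L}-E_{\Lambda_L})=V^L(T_Lv_L^L)+\tfrac12\la v_L^L,T_Lv_L^L\ra .
\]

(ii) The sum $W_{Y_L}$ has $O(L^d)$ nonzero terms. Each component of $A_p(V\chi_{Y_L})(x)$ is $(L/p)^d$ times the integral of a component of $V^L$ over a box. Characteristic functions of boxes form a relatively compact subset of $L^1(\Omega)$, so the expectations of these terms tend to zero uniformly.

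(iii) For $G$ as in \eqref{G}, the expansion used in (i) reduces the claim to $\tr(B\Gamma_L)\to0$. We have
\[
\tr(\chi_A\Gamma_L)=\int_A\rho_L(|V^L(y)|^2)\,dy\le C|A|
\]
for measurable $A\subset\Omega$. If $A$ is compact, approximation by finite rank operators gives $\tr(\chi_AB\chi_A\Gamma_L)\to0$. By the Cauchy--Schwarz inequality, the rest of the trace is at most $C|\Omega\setminus A|^{1/2}$ in absolute value, and this is arbitrarily small.

For a classical system, $S^L\to u$ weakly$^*$ in probability. This covers the remaining admissible $G$.
\end{proof}

For $w\in\cU(Q)$ define
\[
\gamma(w)=\inf\Big\{\liminf_{j\to\infty}\ell_j^{-d}F(\rho_j)\Big\}-\frac12\la w,Tw\ra .
\]
The infimum is over all integers $\ell_j\to\infty$ and all states $\rho_j$ on $Q_{\ell_j}=\Lambda_{\ell_j}(Q)$ concentrating at $w$. Such states exist: take product states whose one-site expectations are the cell averages of $w$.

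Clearly $|\gamma|\le C$. A diagonal argument shows that the infimum is attained and that $\gamma$ is lower semicontinuous in $L^2(Q)$. We set
\[
f(m)=\gamma(m\chi_Q),\qquad m\in\cR .
\]
By Lemma~\ref{split}(i), $\gamma(w)$ is also the least limit point of
\begin{equation}\label{fluct}
\ell_j^{-d}\big(\rho_j(E_{Q_{\ell_j}})-\beta^{-1}s(\rho_j)\big)
\end{equation}
over the same sequences, for any choice of reference functions converging to $w$.

\subsection{The lower bound}
We prove Theorem~\ref{main}(a), taking the cell averages of $u$ as reference functions. Fix $a=2^{-k}$, and consider the open dyadic cubes $D=y_D+aQ$ contained in $\Omega$. Let $\Omega_a$ be their union.

In each $\Lambda_L(D)$ choose a lattice cube $Y_D$ of side $\lfloor aL\rfloor-1$. After a translation, the restrictions $\rho_{L,D}$ of $\rho_L$ to $Y_D$ concentrate at the profile $u_D(y)=u(y_D+ay)$ on $Q$.

Apply Lemma~\ref{dec} to the cubes $Y_D$ with $p=\lfloor\delta L\rfloor$. We have
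\[
\limsup L^{-d}|R|\le|\Omega\setminus\Omega_a|+CN\delta/a,
\]
and the terms $W_{Y_D}$ are negligible by Lemma~\ref{split}(ii). Subadditivity of the entropy gives
\[
s(\rho_L)\le\sum_Ds(\rho_{L,D})+|R|\log q .
\]
We let $L\to\infty$, then $\delta\to0$, and then $\ep\to0$. By Lemma~\ref{split}(i) and \eqref{fluct},
\[
\liminf L^{-d}F(\rho_L)\ge\frac12\la u,Tu\ra+\sum_D|D|\,\gamma(u_D)-C|\Omega\setminus\Omega_a| .
\]
For almost every $y\in\Omega$, the Lebesgue differentiation theorem gives $u_D\to u(y)\chi_Q$ in $L^2(Q)$ as the dyadic cube $D\ni y$ shrinks. Since $\gamma$ is bounded and lower semicontinuous, Fatou's lemma completes the proof as $a\to0$. \qed

\subsection{The upper bound}
We prove Theorem~\ref{main}(b). Suppose first that $u$ takes constant values $m_i$ on finitely many disjoint open sets $\Omega_i$, which have null boundaries and cover $\Omega$ up to a null set. We make the following temporary assumption.
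\begin{itemize}
\item[$(*)$] There are integers $\ell=\ell(L)\to\infty$ with $\ell/L\to0$ and, for each $i$, states $\rho^i_\ell$ on $Q_\ell$ that concentrate at $m_i\chi_Q$ and along which \eqref{fluct} tends to $f(m_i)$.
\end{itemize}
Put a copy of $\rho^i_\ell$ on each cube $Y$ of the grid of side $\ell$ that is contained in $\Lambda_L(\Omega_i)$. Put any state on the remaining $o(L^d)$ sites, and let $\rho_L$ be the product.

Let $\overline S_Y$ be the average of $S_x$ over $Y$, and choose $x_Y\in Y$. For $\phi\in C_c^1(\Omega;\R^n)$, the matrix $S^L(\phi)$ differs by $o(1)$ in norm from $\sum_Y(\ell/L)^d\phi(x_Y/L)\cdot\overline S_Y$. Since $\rho^i_\ell(|\overline S_{Q_\ell}-m_i|^2)\to0$, the states $\rho_L$ concentrate at $u$.

Use the reference value $m_i$ on $\Lambda_L(\Omega_i)$, and apply Lemma~\ref{dec} with $p=\lfloor\delta\ell\rfloor$. Now $|R|\le(CN\delta+o(1))L^d$. Lemma~\ref{split}(ii), used at the scale $\ell$, gives $\sum_Y\rho_L(W_Y)=o(L^d)$. The entropy of a product is additive, so
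\[
\limsup L^{-d}F(\rho_L)\le\sum_i|\Omega_i|f(m_i)+\frac12\la u,Tu\ra+C(\ep+N\delta).
\]
Letting $\delta\to0$ and then $\ep\to0$, and using part (a), we obtain $L^{-d}F(\rho_L)\to I_\Omega(u)$.

We next remove $(*)$. If $u$ has a single value $m$, take an increasing sequence $\ell_j$ along which $f(m)$ is attained, and let $\ell(L)$ be its largest term below $\sqrt L$. Then $(*)$ holds. The result just proved, with $\Omega=Q$, shows that $f(m)$ is attained along the sequence of \emph{all} integers. Therefore $(*)$ holds for any finite set of values, with $\ell=\lfloor\sqrt L\rfloor$.

Finally, let $u$ be arbitrary and put $U=(u,f(u))$. Partition $\Omega$, up to a null set, into its intersections with the dyadic cubes of side $a$. Let $\overline U_a$ be the function given on each piece by the average of $U$.

Choose one point uniformly at random in each piece, and let $U_a=(u_a,f(u_a))$ be the step function of the sampled values. The expectation of $\|U_a-U\|_2^2$ is $2\|\overline U_a-U\|_2^2$, which tends to zero. Thus the points can be chosen so that $u_a\to u$ and $f(u_a)\to f(u)$ in $L^2(\Omega)$. Then $I_\Omega(u_a)\to I_\Omega(u)$, and a diagonal argument concludes. \qed

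\medskip
Parts (a) and (b), with one more diagonal argument, show that $I_\Omega$ is weakly$^*$ lower semicontinuous on $\cU(\Omega)$.

\subsection{Selecting a macroscopic profile}
Gibbs states need not concentrate. In a classical system one would condition on the values of finitely many averages. For a quantum system we use an approximate measurement instead. Write $\widetilde H=H_{\Lambda_L}+L^dG(S^L)$ and $\widetilde F(\rho)=\rho(\widetilde H)-\beta^{-1}s(\rho)$, and note that $|\widetilde F|\le CL^d$.

\begin{lemma}\label{select}
Given states $\rho_L$ along a sequence $L\to\infty$, there are a subsequence, a profile $u\in\cU(\Omega)$ and states $\rho'_L$ concentrating at $u$ such that $\widetilde F(\rho_L')\le\widetilde F(\rho_L)+o(L^d)$.
\end{lemma}

\begin{proof}
Let $Z_j=S^L(\phi_j)$. For fixed $t$, the unitary $e^{itZ_j}$ is a tensor product of one-site unitaries, each within $O(L^{-d})$ of the identity. Conjugation by it changes each $S_x$ by $O(L^{-d})$, and it changes $\Phi(X)$ by at most $\|\Phi(X)\|\min\{2,O(|X|L^{-d})\}$. By \eqref{CS}, it therefore changes $L^{-d}\widetilde H$ and each $Z_{j'}$ by $o(1)$ in norm. Fourier inversion and dominated convergence give
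\begin{equation}\label{comm}
\|[\theta(Z_j),\widetilde H]\|=o(L^d),\qquad\|[\theta(Z_j),\theta'(Z_{j'})]\|=o(1)
\end{equation}
for any two functions $\theta,\theta'\in C_c^\infty(\R)$. For classical systems these commutators vanish.

Fix an integer $k$ and $\delta\in(0,1/2)$. Choose finitely many real $\theta_r\in C_c^\infty(\R)$, each supported within distance $\delta$ of a point $t_r$, such that $\sum_r\theta_r^2=1$ on an interval containing the spectra of all $Z_j$. For $r=(r_1,\dots,r_k)$ set
\[
K_r=\theta_{r_1}(Z_1)\cdots\theta_{r_k}(Z_k),\qquad\pi_r=\tr(K_r\rho_LK_r^*),\qquad\rho^r=\pi_r^{-1}K_r\rho_LK_r^*,
\]
the last only when $\pi_r>0$. The number $\nu$ of multi-indices does not depend on $L$, and $\sum K_r^*K_r=\sum K_rK_r^*=1$.

A unital channel does not decrease entropy, and mixing $\nu$ states adds at most $\log\nu$ to their average entropy \cite{We}. Hence $\sum\pi_rs(\rho^r)\ge s(\rho_L)-\log\nu$. Together with \eqref{comm}, this gives
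\[
\sum_r\pi_r\widetilde F(\rho^r)\le\widetilde F(\rho_L)+o(L^d).
\]
The indices with $\pi_r<\delta/\nu$ have total weight at most $\delta$. So some $r$ satisfies
\[
\pi_r\ge\delta/\nu,\qquad\widetilde F(\rho^r)\le\widetilde F(\rho_L)+(C\delta+o(1))L^d .
\]
For $j\le k$ we use \eqref{comm} to move the factor $\theta_{r_j}(Z_j)$ to the left of $K_r$. In the Hilbert--Schmidt norm this gives
\[
\|(Z_j-t_{r_j})K_r\rho_L^{1/2}\|\le\delta\pi_r^{1/2}+o(1).
\]
Thus the variance of $Z_j$ in $\rho^r$ is at most $\delta^2+o(1)$.

Letting $k\to\infty$ and $\delta\to0$ slowly, we obtain states $\rho_L'$ that satisfy the required inequality and in which the variance of every $Z_j$ tends to zero. Along a subsequence the functions $\rho_L'(S^L)$ converge weakly$^*$. The limit belongs to $\cU(\Omega)$, because $\cR$ is closed and convex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,{\rm(c)}]
By the Gibbs variational principle, the expression under the limit in \eqref{limit} is $L^{-d}\min\widetilde F$. Part (b) and Lemma~\ref{split}(iii) bound its upper limit by $\inf(I_\Omega+G)$.

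Now apply Lemma~\ref{select} to minimising states along a sequence that realises the lower limit. By part (a) and Lemma~\ref{split}(iii), the lower limit is at least $I_\Omega(u)+G(u)$ for some $u\in\cU(\Omega)$. So the limit exists and the infimum is attained.
\end{proof}

\section{Quasiconvexity and ellipsoidal samples}

\subsection{Quasiconvexity of $f$}
We prove Theorem~\ref{ell}(a). Let $u\in\cU(Q)$ have mean $m$, and let $w$ be the periodic extension of $u-m$. The functions $w_j(y)=w(jy)\chi_Q(y)$ converge weakly to zero.

For $k\in\Z^d\setminus\{0\}$ the symbols $M(\xi+2\pi jk)$ converge boundedly to $M(k)$ as $j\to\infty$. It follows that
\[
\la w_j,Tw_j\ra\to\sum_{k\ne0}\widehat u_k^{\,*}M(k)\widehat u_k,
\]
first when $w$ is a trigonometric polynomial and then in general by density. Also $\la w_j,T(m\chi_Q)\ra\to0$ and $\int_Qf(m+w_j)=\int_Qf(u)$. The lower semicontinuity inequality $I_Q(m\chi_Q)\le\liminf I_Q(m\chi_Q+w_j)$ is therefore \eqref{qc} for $f$.

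Now let $u$ depend only on $k\cdot y$ modulo $1$, and let it take the values $m_1,m_2$ on fractions $t,1-t$ of $Q$. Then \eqref{qc} reads
\[
f(tm_1+(1-t)m_2)\le tf(m_1)+(1-t)f(m_2)+\tfrac12t(1-t)(m_1-m_2)\cdot M(k)(m_1-m_2).
\]
This says that $f(m)+\frac12m\cdot M(k)m$ is convex. Rational directions are dense, so the same holds for every $\xi\ne0$. \qed

\subsection{Optimality of the uniform profile}
We need a version of \eqref{qc} for compactly supported perturbations.

\begin{lemma}\label{compact}
Let $g$ be $M$-quasiconvex, let $u\in\cU(\Omega)$ have mean $m$ over $\Omega$, and set $w=u-m\chi_\Omega$. Then
\[
|\Omega|\,g(m)\le\int_\Omega g(u)\,dy+\frac12\la w,Tw\ra .
\]
\end{lemma}

\begin{proof}
Take a cube of side $r$ containing $\Omega$, and apply \eqref{qc} to the rescaling of $m+w$ from this cube to $Q$. After multiplication by $r^d$ we obtain
\[
|\Omega|\,g(m)\le\int_\Omega g(u)\,dy+\frac1{2r^d}\sum_{k\ne0}\widehat w(2\pi k/r)^*M(k)\,\widehat w(2\pi k/r).
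\]
For a smooth compactly supported $w$ the last term is a Riemann sum, which tends to $\frac12\la w,Tw\ra$ as $r\to\infty$. By Parseval's identity these quadratic forms are bounded in $L^2$, uniformly in $r$. The convergence therefore holds for our $w$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ell}\,{\rm(b)}]
Write $u=m\chi_E+w$ with $\int w=0$. By Lemma~\ref{const}, the cross term $\la w,T(m\chi_E)\ra$ vanishes. Lemma~\ref{compact} then gives
\[
I_E(u)=\int_Ef(u)\,dy+\frac12\la w,Tw\ra+\frac{|E|}2m\cdot D_Em\ge|E|\Big(f(m)+\frac12m\cdot D_Em\Big)=I_E(m\chi_E).
\]
Formula \eqref{shape} follows from \eqref{limit} with $G(u)=-h\cdot\int u$.
\end{proof}

\subsection{The converse}
We prove Theorem~\ref{ell}(c). Let $g$ be continuous and $M$-quasiconvex on a polytope $\cR$, and triangulate $\cR$ with mesh at most $\delta$. Consider the classical system whose spin takes as values the $q$ vertices of the triangulation. Let $\Phi$ consist of the one-site energies $g(S_x)$, and let $J=J_M$.

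Take the reference value $m$. For a configuration $\sigma$ on $Q_\ell$ with average $m_\sigma$, Lemma~\ref{compact} gives
\[
\ell^{-d}E_{Q_\ell}(\sigma)=\int_Qg(\sigma^\ell)\,dy+\frac12\la\sigma^\ell-m\chi_Q,T(\sigma^\ell-m\chi_Q)\ra\ge g(m_\sigma)-C|m_\sigma-m| .
\]
In states concentrating at $m\chi_Q$ we have $m_\sigma\to m$ in probability. Hence $f(m)\ge g(m)-\beta^{-1}\log q$.

Constant configurations show that $f\le g$ at the vertices. Write $m=\sum t_ia_i$ as a convex combination of vertices with $|a_i-m|\le\delta$. The convexity statement in part (a) gives
\[
f(m)\le\sum_it_ig(a_i)+\tfrac12\delta^2\sup\|M\| .
\]
Choosing first $\delta$ small and then $\beta$ large makes $\sup|f-g|$ arbitrarily small. \qed

\begin{remark}[$I_\Omega$ need not be convex]\label{nonconvex}
Let $d=2$, identify $\R^4$ with the $2\times2$ matrices, and let $\cR=[-2,2]^4$. For $\ep>0$ define
\[
m\cdot M(\omega)m=\frac{|m\omega^\perp|^2}{2\ep}\quad(|\omega|=1),\qquad g(m)=|\det m|+\ep|m|^2 .
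\]
Since $|\det m|\le|m\omega||m\omega^\perp|$, Parseval's identity shows that the two forms $\pm\det m+\ep|m|^2$ are $M$-quasiconvex. So is their maximum $g$.

On the unit disc take $u=\operatorname{diag}(1,\operatorname{sgn}y_2)$, and perturb it by $t\nabla w$ with $w\in C_c^\infty$. We have $T\nabla w=0$. For small $t$, the functional with density $g$ is a quadratic polynomial in $t$ with leading coefficient
\[
\int\big(\operatorname{sgn}(y_2)\det\nabla w+\ep|\nabla w|^2\big)\,dy=2\int_{\{y_2=0\}}w_1\,\partial_1w_2\,dy_1+\ep\int|\nabla w|^2\,dy .
\]
This is negative for a suitable $w$ and small $\ep$. Failure of convexity persists under uniform approximation of $g$, so by Theorem~\ref{ell}(c) it occurs for actual lattice systems.
\end{remark}

\section{Other boundary conditions}

\subsection{Periodic boundary conditions}
Simulations usually replace $J$ by the convolution $J^{\rm per}$ on $(\Z/\ell\Z)^d$ with symbol $\widehat J(2\pi k/\ell)$. The value at $k=0$ is a symmetric matrix $M_0$ chosen by convention \cite{Kh,LPS}. Let $H^{\rm per}_\ell$ be the Hamiltonian \eqref{H} on $Q_\ell$ with this replacement.

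\begin{corollary}\label{per}
For $h\in\R^n$, with the same function $f$ as above,
\[
\lim_{\ell\to\infty}\frac1{\beta\ell^d}\log\tr e^{-\beta(H^{\rm per}_\ell-\sum_xh\cdot S_x)}=\max_{m\in\cR}\Big\{h\cdot m-f(m)-\frac12m\cdot M_0m\Big\}.
\]
\end{corollary}

\begin{proof}
We proved \eqref{loc} pointwise for the symbols, and it holds at $k=0$ after enlarging $C$. It is therefore valid on the discrete torus. Periodising $J_p$ and $A_p$ affects only the sites within distance $Np$ of the boundary. With $p=\lfloor\delta\ell\rfloor$ and $\delta$ small, we obtain
\[
\pm\la V,(J^{\rm per}-J)V\ra\le C\big((\ep+N\delta)\ell^d+W_{Q_\ell}\big).
\]
By Lemma~\ref{split}(ii), the two fluctuation energies agree up to $o(\ell^d)$ in concentrating states.

On periodic step functions $J^{\rm per}$ acts as a multiplier. These multipliers converge strongly to the one equal to $M(k)$ for $k\ne0$ and to $M_0$ for $k=0$, and the proof of Lemma~\ref{split}(i) applies to them. Hence parts (a) and (b) of Theorem~\ref{main} hold for $H_\ell^{\rm per}$ with the functional
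\[
\int_Qf(u)\,dy+\frac12\sum_{k\ne0}\widehat u_k^{\,*}M(k)\widehat u_k+\frac12\widehat u_0\cdot M_0\widehat u_0 .
\]
Lemma~\ref{select} uses only a bound on the norm of $J$, so part (c) holds too. By \eqref{qc}, constants minimise this functional at a given mean.
\end{proof}

\subsection{Elastic bodies}
Consider a homogeneous linearly elastic medium with an arbitrary positive definite elasticity tensor $\mathsf C$, and write $|e|_{\mathsf C}^2=e:\mathsf Ce$. A composition $m$ produces a misfit strain $\epsilon(m)$, which is linear in $m$. In $L^2(\R^d;\mathrm{Sym}_d)$, with the norm given by $\mathsf C$, consider three closed subspaces:
\begin{itemize}
\item $X_\infty$, generated by the symmetric gradients $e(w)$ with $w\in C_c^\infty(\R^d;\R^d)$;
\item $X_{\rm c}$, generated by the fields $e(w)$ with $w\in C_c^\infty(\Omega;\R^d)$;
\item $X_{\rm f}$, generated by the fields $\chi_\Omega e(w)$ with $w\in H^1(\Omega;\R^d)$.
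\end{itemize}
They describe a sample embedded in an infinite matrix, a clamped sample, and a sample with a free surface. The elastic energy of a profile, and the Hamiltonian of the alloy, are
\[
\cE_*(u)=\tfrac12\operatorname{dist}^2(\epsilon(u),X_*),\qquad H^*_L=\sum_{X\subset\Lambda_L}\Phi(X)+L^d\cE_*(S^L),\qquad *\in\{\infty,{\rm c},{\rm f}\}.
\]
By Plancherel's theorem $\cE_\infty(u)=\frac12\la u,Tu\ra$, where
\[
m\cdot M(\xi)m=\min_{a\in\R^d}|\epsilon(m)-a\odot\xi|_{\mathsf C}^2
\]
and $\odot$ is the symmetrised tensor product. Let $f$ be the density associated with $\Phi$ and $J_M$. We define the free energy at mean composition $m$ by
\[
\psi_*(m)=\frac1{|\Omega|}\min\Big\{\int_\Omega f(u)\,dy+\cE_*(u): u\in\cU(\Omega),\ \int_\Omega u=m|\Omega|\Big\}.
\]

\begin{corollary}\label{alloy}
For each of the three boundary conditions, Theorem~\ref{main} holds for $H_L^*$ with the functional $\int_\Omega f(u)+\cE_*(u)$. Moreover:
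\begin{itemize}
\item[(i)] $\psi_\infty(m)=f(m)+\frac12m\cdot D_\Omega m$ if $\Omega$ is an ellipsoid;
\item[(ii)] $\psi_{\rm c}(m)=f(m)+\frac12|\epsilon(m)|_{\mathsf C}^2$ for every $\Omega$;
\item[(iii)] $f^{**}\le\psi_{\rm f}\le f$ for every $\Omega$, where $f^{**}$ is the convex envelope of $f$.
\end{itemize}
\end{corollary}

\begin{proof}
Each $X_*$ contains $X_{\rm c}$. If $P_*$ is the orthogonal projection onto $X_*\ominus X_{\rm c}$, then
\[
\cE_*(u)=\cE_{\rm c}(u)-\tfrac12\|P_*\epsilon(u)\|^2 .
\]
In $\Omega$, a field $e$ in the range of $P_*$ satisfies the Saint-Venant compatibility equations and $\operatorname{div}\mathsf Ce=0$. This system is elliptic, so interior estimates show that $\chi_AP_*$ is compact for every compact $A\subset\Omega$. Hence $\cE_*-\cE_\infty$ is admissible. The first claim follows from Theorem~\ref{main} and Lemma~\ref{split}(iii). As in Section~3, the limit functional is weakly$^*$ lower semicontinuous, so the minimum defining $\psi_*$ exists.

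Part (i) is Theorem~\ref{ell}(b). For (ii), write $u=m\chi_\Omega+w$ with $\int w=0$. Fields in $X_{\rm c}$ have mean zero, so
\[
\cE_{\rm c}(u)=\tfrac12|\Omega|\,|\epsilon(m)|_{\mathsf C}^2+\cE_{\rm c}(w).
\]
Since $\cE_{\rm c}(w)\ge\cE_\infty(w)$, Lemma~\ref{compact} applies. Part (iii) follows from Jensen's inequality, because $\cE_{\rm f}$ is nonnegative and vanishes on constants.
\end{proof}

\begin{remark}[Failure of the common tangent construction]
Consider a binary alloy, with $S_x=\pm1$ and $\Phi=0$. Suppose that its misfit is incompatible, that is, $b=\min M>0$. Since $J_M\ge b$, formula \eqref{fluct} gives
\[
f(m)\ge\frac b2(1-m^2)-\frac{\log2}\beta,\qquad f(\pm1)\le0 .
\]
At $\beta=\infty$, the convexity of $f+bm^2/2$ then forces $f=b(1-m^2)/2$. This is the formula of Khachaturyan and Kohn \cite{Kh,Ko}.

For every $\beta>2b^{-1}\log2$, the function $f$ is even and positive near $0$, while $f^{**}(0)=\min f\le0$. We claim that $\psi_{\rm f}(0)>f^{**}(0)$ if $\Omega$ is connected. Otherwise some $u$ of mean zero has $\cE_{\rm f}(u)=0$ and $f(u)\le0$ almost everywhere. Then $u\,\epsilon(1)$ satisfies the Saint-Venant equations. As $\epsilon(1)$ is not of the form $a\odot\xi$, these form an elliptic system for $u$. So $u$ is continuous and vanishes somewhere in $\Omega$, and $f(u)>0$ near that point, a contradiction.

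Thus a coherent sample with a free surface does not attain the common tangent, as predicted in \cite{Ca,CL}, whatever the anisotropy of the medium.
\end{remark}

\end{document}
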